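\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hol}{\mathbf{hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\eps}{\varepsilon}

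\title{Generalized Staircases: Ergodicity in Almost Every Direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of the Kerckhoff--Masur--Smillie theorem for $\Z$-periodic translation surfaces. Each stratum of genus at least three contains a finite union of proper orbit closures such that, for every surface outside this union, every recurrent $\Z$-cover is ergodic in almost every direction. In genus two the same holds for all ramified recurrent covers. In particular, the non-ergodicity found by Fr\k{a}czek and Ulcigrai for square-tiled surfaces of genus two disappears for most square-tiled surfaces of higher genus.
\end{abstract}

\maketitle

\section{Introduction}

On every compact translation surface, the straight-line flow is ergodic in almost every direction \cite{KMS}. A basic problem about infinite translation surfaces is to decide how much of this theorem survives for $\Z$-covers of compact surfaces. Hooper and Weiss \cite{HoW} described these covers by classes $w\in H_1(M,P;\Z)$, where $P$ is a finite set containing the ramification points. They showed that the cover $\widetilde M_w$ is recurrent in almost every direction exactly when $w$ has zero holonomy. What remains is to determine which recurrent covers are ergodic.

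The known results point both ways. Ergodicity in almost every direction holds for the infinite staircase \cite{HHW}, for covers which have a lattice Veech group and contain an infinite strip \cite{HuW}, and for the ramified covers of square-tiled surfaces considered in \cite{RT}. There are also theorems on skew products over interval exchanges in which the discontinuities of the cocycle are chosen at random \cite{CR,ABT}, or in which a symmetry is present \cite{BT}. On the other hand, Fr\k{a}czek and Ulcigrai \cite{FU} proved that every unramified recurrent $\Z$-cover of a square-tiled surface of genus two is non-ergodic in almost every direction. They and Fr\k{a}czek and Hubert \cite{FH} found the same behavior in wind-tree models.

We show that ergodicity is the rule. In each component of a stratum of pairs $(M,P)$ of genus at least three, there is a finite union $\cE$ of proper $\SL(2,\R)$-orbit closures such that, for \emph{every} $(M,P)\notin\cE$, \emph{every} recurrent $\Z$-cover of $M\smallsetminus P$ is ergodic in almost every direction. In genus two this holds for every ramified recurrent cover (Theorem \ref{thm:main}). Only the direction is chosen at random, and nothing is assumed about Veech groups. The theorem therefore applies to a set of square-tiled surfaces of density one (Corollary \ref{cor:square}), which no statement about almost every surface could reach. In $\cH^{hyp}(4)$ it applies outside finitely many closed orbits (Corollary \ref{cor:hyp}). For square-tiled surfaces of large degree in $\cH(1,1)$, a recurrent cover turns out to be ergodic in almost every direction if and only if it is ramified (Corollary \ref{cor:11}). Neither the set $\cE$ nor the restriction in genus two can be removed (Section \ref{sec:sharp}). Our proof does not determine $\cE$ effectively.

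The deck displacement along a long orbit is a sum of conditionally independent integers, one for each scale. Ergodicity follows if the law $\mu$ of this sum is nearly translation invariant (Lemma \ref{lem:criterion}; compare \cite{CW}). To obtain this we adapt Shmerkin's method for Bernoulli convolutions \cite{Sh}, which combines a dimension estimate with Fourier decay. The decay of $\widehat\mu$ (Proposition \ref{prop:decay}) comes from an exclusion argument of Erd\H{o}s--Kahane type, related to those in \cite{AF,AD,BS}. For unramified covers it uses the positivity of the third Lyapunov exponent, and this is where genus two is different. The dimension estimate (Proposition \ref{prop:Lp}) says that, for a fixed $p<2$, the integral of $|\widehat\mu|^p$ is almost as small as the size of the support of $\mu$ allows.

The difficulty is that a single surface has no parameters to average over other than the direction. We first count coincidences between displacements for Masur--Veech typical surfaces, by a transversality argument in the spirit of \cite{So}. Over a bounded range of scales this count is an open condition, and the resulting bounds multiply across scales. A similar semicontinuity is used in \cite{HS}. Equidistribution \cite{EM,EMM,CE} then carries the estimate to every surface outside finitely many orbit closures, as in the finiteness theorems of \cite{MW,EFW}.

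\section{$\Z$-covers and the holonomy-free bundle}

We write $x=(M,P)$ for a compact translation surface $M$ of area one and genus $g\ge 2$, together with a finite set $P$ of labeled points containing the singularities. Saddle connections and separatrices are taken relative to $P$, and $M^\circ=M\smallsetminus P$. Put
\[
H_x=H_1(M,P;\R),\qquad \Lambda_x=H_1(M,P;\Z),\qquad K_x=\ker(\hol:H_x\to\R^2),
\]
and $K^0_x=K_x\cap H_1(M;\R)$. The space $K_x^0$ is symplectic, of dimension $2g-2$. The intersection pairing $\langle\cdot,\cdot\rangle$ identifies $\Lambda_x$ with the dual of $H_1(M^\circ;\Z)$.

\begin{definition}[\cite{HoW}]
For a primitive $w\in\Lambda_x$, let $\widetilde M_w$ be the connected $\Z$-cover of $M^\circ$ defined by $\gamma\mapsto\langle w,\gamma\rangle$. It is \emph{recurrent} if $w\in K_x$. We call $w$ and $\widetilde M_w$ \emph{ramified} if the boundary $\partial w\in H_0(P;\Z)$ is non-zero.
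\end{definition}

If $w$ is ramified, let $m(w)$ be the least absolute value of a non-zero coefficient of $\partial w$. Otherwise let $m(w)=1$.

Fix a connected component $\cH$ of a stratum of such pairs, with Masur--Veech probability measure $\nu$. Let
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad U=\{u_s:s\in\R\}.
\]
Up to speed, the vertical flow on $u_sx$ is the flow on $x$ in direction $(-s,1)$. For $A\in\SL(2,\R)$, we identify the homology of $Ax$ with that of $x$ by the affine map. This respects $\Lambda$, $K$ and $K^0$.

Define a norm $\|y\|_x$ on $H_x$ as the infimum of $\sum|c_j|\,\mathrm{length}(\sigma_j)$ over all expressions $y=\sum c_j[\sigma_j]$, where the $\sigma_j$ are saddle connections. A $C$-bi-Lipschitz homeomorphism of pairs changes this norm by a factor of at most $C$. So the norm is continuous in $x$, and
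\[
\|A\|^{-1}\|y\|_x\le\|y\|_{Ax}\le\|A\|\,\|y\|_x .
\]
We write $\dist_x$ for the associated distance. Note that $\|u_s\|\le2$ for $|s|\le1$.

We use the following results. The last three are usually stated without regular marked points. The general case follows by passing to a locus of covers branched over $P$.

\begin{enumerate}
\item[(R1)] \cite{Fo,AV} The Lyapunov exponents of $H$ over $(a_t,\nu)$ are $1=\chi_1>\chi_2>\dots>\chi_g>0$, their negatives, and $0$ with multiplicity $\#P-1$. Those of $K$ are obtained by omitting $\pm1$. We write $E_j(x)$ for the Oseledets line of $\chi_j$. The lines $E_2,\dots,E_g$ span an isotropic subspace of $K^0$.
\item[(R2)] \cite{EM}, \cite[Theorem 2.1, Corollary 2.5, Proposition 2.16]{EMM} Each $\SL(2,\R)$-orbit closure is an affine invariant submanifold $\cN$, and carries an ergodic invariant probability measure $\nu_\cN$. There are countably many such submanifolds. If no infinite subsequence of $(\cN_j)$ lies in a proper one, then $\nu_{\cN_j}\to\nu$.
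\item[(R3)] \cite[Theorem 1.1]{CE} If $\cN$ is the orbit closure of $x$, then for a.e.\ $s$ the trajectory $(a_tu_sx)_{t\ge0}$ equidistributes with respect to $\nu_\cN$.
\item[(R4)] \cite[Theorem 1.2]{EFW} The algebraic hull of $K$ over $(\SL(2,\R),\nu)$ is the connected group $\mathrm{Sp}(K^0_x)\ltimes\mathrm{Hom}(K_x/K^0_x,K^0_x)$. In particular, this group preserves each member of any measurable invariant field of finite sets of subspaces of $\bigwedge^dK^*$.
\end{enumerate}

In \cite{CE}, rotations are used in place of $u_s$. The two versions are equivalent because $u_s$ is a lower triangular matrix times a rotation. Statement (R4) is dual to the one in \cite{EFW}, since $K_x$ is the annihilator of the tautological plane in $H^1(M,P;\R)$.

\begin{definition}
An \emph{exceptional set} is a finite union of proper affine invariant submanifolds of $\cH$. It is closed, $\SL(2,\R)$-invariant and $\nu$-null.
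\end{definition}

For $d\in\{1,2\}$ with $d<g$, define the slow subspace
\[
S_d(x)=\Big\{y\in H_x:\ \limsup_{t\to\infty}\tfrac1t\log\|y\|_{a_tx}<\chi_{d+1}\Big\}.
\]
The next lemma is proved by a classical argument of Furstenberg.

\begin{lemma}\label{lem:transverse}
For $\nu$-a.e.\ $x$ and every $d$-dimensional subspace $V\subset K_x$, we have $V\cap S_d(u_sx)=0$ for a.e.\ $s$.
\end{lemma}

\begin{proof}
If $B$ is lower triangular, then $a_tBa_{-t}$ is bounded for $t\ge0$, so $S_d(Bx)=S_d(x)$. Thus $S_d(Ax)$ depends only on the coset of $A$ modulo the lower triangular group. These cosets form a circle, which the $u_s$ parametrize up to one point.

For a.e.\ $x$, the space $S_d(x)\cap K_x$ has codimension $d$ in $K_x$. Let $\alpha(x)\subset\bigwedge^dK_x^*$ be the line spanned by a $d$-form with this kernel. Fix a symmetric, $\mathrm{SO}(2)$-bi-invariant probability measure $\mathsf p$ on $\SL(2,\R)$ equivalent to Haar measure. Let $\zeta_x$ be the law of $\alpha(Ax)$ when $A$ has law $\mathsf p$. We must show that $\zeta_x(V^\perp)=0$, where $V^\perp$ is the space of forms vanishing on $V$. The measures $\zeta_{Ax}$ and $\zeta_x$ are equivalent. Both $\mathsf p$ and $\mathsf p*\mathsf p$ project to the uniform measure on the circle of cosets, so
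\begin{equation}\label{eq:stationary}
\zeta_x=\int\zeta_{Ax}\,d\mathsf p(A).
\end{equation}

Consider the subspaces of positive $\zeta_x$-mass which have the least possible dimension. Two of them intersect in a null set. So their masses have a maximum $f(x)$, attained on a finite family $\cZ(x)$. By \eqref{eq:stationary}, $f(x)\le\int f(Ax)\,d\mathsf p(A)$. Both sides have the same $\nu$-integral, so they agree a.e. It follows that $\cZ(x)\subset\cZ(Ax)$ for a.e.\ $(x,A)$, and equality holds by the symmetry of $\mathsf p$. By (R4), each member of $\cZ(x)$ is invariant under the algebraic hull. The set of $x$ for which $\alpha(x)$ lies in a member of $\cZ(x)$ is $a_t$-invariant and has positive measure, so it has full measure. Hence $\zeta_x$ is carried by the union of $\cZ(x)$.

Suppose $\zeta_x(V^\perp)>0$. By minimality of dimension, $V^\perp$ contains some $Z\in\cZ(x)$. The $d$-planes on which all forms in $Z$ vanish make up a closed hull-invariant set containing $V$. We claim that this set contains every isotropic $d$-plane of $K^0_x$.

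Write $K_x=K^0_x\oplus C$. After applying an element of $\mathrm{Hom}(C,K_x^0)$, we may assume that $V$ projects isomorphically onto a $d$-plane $V_0\subset K^0_x$. Since $d\le g-1$, some Lagrangian meets $V_0$ trivially. It contains a $d$-plane $V^-$ which pairs non-degenerately with $V_0$. Choose an isotropic $d$-plane $V^+$ dual to $V^-$. The map which is $e^{\pm t}$ on $V^\pm$, and is the identity on their symplectic complement and on $C$, belongs to the hull. As $t\to\infty$, the image of $V$ under this map tends to $V^+$. The symplectic group is transitive on isotropic $d$-planes, which proves the claim.

However, $Z$ contains $\alpha(Ax)$ for some Oseledets regular point $Ax$, and $\alpha(Ax)$ does not vanish on the isotropic space $E_2(Ax)\oplus\dots\oplus E_{d+1}(Ax)$. This is a contradiction.
\end{proof}

Let $\widehat\cH$ be the space of isomorphism classes of pairs $(x,[v])$ with $x\in\cH$ and $0\ne v\in K_x$, where $[v]=\R v$. The projection $\widehat\cH\to\cH$ is proper and equivariant. Let $\widehat\nu$ be the image of $\nu$ under $x\mapsto(x,E_2(x))$. The following proposition is our only means of passing from typical surfaces to individual ones. Its proof uses ideas from \cite{BEW} and \cite{CE}.

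\begin{proposition}\label{prop:frequency}
Let $\ell,\eps>0$, and let $G\subset\widehat\cH$ be open with $\widehat\nu(G)>1-\eps$. There is an exceptional set $\cE$ such that for every $x\notin\cE$, every non-zero $w\in K_x$ and a.e.\ $s$, the set
\[
\{k\ge0:\ a_{k\ell}u_s(x,[w])\in G\}
\]
has lower density greater than $1-\eps$.
\end{proposition}

We will also apply this to open subsets of $\cH$, by taking preimages.

\begin{proof}
By a \emph{lift} of $\nu_\cN$ we mean a probability measure on $\widehat\cH$ which projects to $\nu_\cN$ and is invariant under $a_\ell$ and $U$. Let $\vartheta$ be a lift of $\nu$. By $U$-invariance, Fubini's theorem and Lemma \ref{lem:transverse}, we have $v\notin S_1(x)$ for $\vartheta$-a.e.\ $(x,[v])$. For such a pair, $\dist_{a_tx}(v,E_2)/\|v\|_{a_tx}\to0$. Invariance under $a_\ell$ forces this ratio to vanish a.e. Thus $\widehat\nu$ is the only possible lift of $\nu$.

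Call $\cN$ \emph{bad} if $\nu_\cN$ has a lift giving $G$ mass at most $1-\eps$. Enumerate the proper affine invariant submanifolds as $\cM_1,\cM_2,\dots$. If no exceptional set contains all the bad submanifolds, choose a bad $\cN_j\not\subset\cM_1\cup\dots\cup\cM_j$ for each $j$. By (R2), $\nu_{\cN_j}\to\nu$. The corresponding lifts then converge to $\widehat\nu$. Since $G$ is open, $\widehat\nu(G)\le1-\eps$, a contradiction. So some exceptional set $\cE$ contains every bad submanifold.

Let $x\notin\cE$, let $\cN$ be its orbit closure, and put $\hat x=(x,[w])$. As $\cN$ is not bad, it suffices to show that for a.e.\ $s$, every limit $\vartheta$ of the measures $\frac1N\sum_{k<N}\delta_{a_{k\ell}u_s\hat x}$ is a lift of $\nu_\cN$. Invariance under $a_\ell$ is clear. Let $r\in\R$, and let $f\in C_c(\widehat\cH)$ be Lipschitz along $U$-orbits. Put
\[
F_k(s)=f(a_{k\ell}u_s\hat x),\qquad f_k(s)=F_k(s+re^{-2k\ell})-F_k(s).
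\]
Then $f_k(s)=(f\circ u_r-f)(a_{k\ell}u_s\hat x)$. The function $f_j$ has Lipschitz constant $O(e^{2j\ell})$. On any bounded interval, a change of variable therefore gives $\int f_jf_k\,ds=O(e^{-2(k-j)\ell})$ for $j\le k$. The strong law of large numbers yields $\frac1N\sum_{k<N}f_k\to0$ a.e. Using countable dense families of $f$ and $r$, we see that for a.e.\ $s$ every limit $\vartheta$ is $U$-invariant.

By (R3), the projection $\vartheta_0$ of $\vartheta$ satisfies $\frac1\ell\int_0^\ell(a_t)_*\vartheta_0\,dt=\nu_\cN$. So the $(a_t)_*\vartheta_0$ are $U$-invariant probability measures. By the Mautner phenomenon $\nu_\cN$ is $U$-ergodic, and hence $\vartheta_0=\nu_\cN$.
\end{proof}

\section{Multiples of a holonomy-free class}

In this section we show that the real multiples of $w$ spend a definite proportion of time away from the lattice $\Lambda$. It is essential that one set of directions works for all the multiples at once. For a compact segment $\sigma\subset H_x$, write $\|\sigma\|_x=\min_{y\in\sigma}\|y\|_x$.

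\begin{lemma}\label{lem:segments}
Suppose $g\ge3$, and put $c=\chi_3/4$. For every $\eps>0$ and all large $\ell$, there is an open set $G\subset\cH$ with $\nu(G)>1-\eps$ and the following property. If $x\in G$ and $\sigma\subset H_x\smallsetminus\{0\}$ is a compact segment parallel to a non-zero vector of $K_x$, then
\[
\mathrm{Leb}\{s\in[-1,1]:\ \|\sigma\|_{a_\ell u_sx}<4e^{c\ell}\|\sigma\|_x\}<\eps .
\]
\end{lemma}

\begin{proof}
Fix a $\nu$-typical $x$, and write $S(s)=S_2(u_sx)$. For any non-zero $w\in K_x$ and any $y\in H_x$,
\begin{equation}\label{eq:span}
\mathrm{span}(w,y)\cap S(s)=0\quad\text{for a.e.\ }s.
\end{equation}
If $y\in K_x$, this follows from Lemma \ref{lem:transverse}. Otherwise $u_s\hol(y)$ has non-zero horizontal component for all but at most one $s$. Then the vectors of $\mathrm{span}(w,y)\smallsetminus\R w$ have exponent $1$, and the lemma takes care of $\R w$.

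We claim that
\begin{equation}\label{eq:uniform}
\sup_\sigma\ \mathrm{Leb}\{s\in[-1,1]:\ \dist_x(\sigma,S(s))\le\delta\|\sigma\|_x\}\longrightarrow0\qquad(\delta\to0).
\end{equation}
Otherwise there are $\delta_j\to0$ and segments $\sigma_j$ with $\|\sigma_j\|_x=1$ for which these measures are bounded below. Choose unit vectors $y_j\in\sigma_j$, and unit vectors $w_j\in K_x$ parallel to $\sigma_j$. We may assume that $y_j\to y$ and $w_j\to w$. For $s$ in a set of positive measure, there are infinitely many $j$ for which some point $y_j+r_jw_j\in\sigma_j$ is within $\delta_j$ of $S(s)$. This point has norm at least one. Dividing by its norm gives a unit vector within $\delta_j$ of $S(s)$, which is a combination of $y_j$ and $w_j$ with coefficients bounded by $2$. A limit of these vectors contradicts \eqref{eq:span}.

By the Oseledets theorem, for a.e.\ $s$ there is $C(s)$ such that
\[
\|y\|_{a_tu_sx}\ge C(s)^{-1}e^{3ct}\dist_x(y,S(s))\qquad(y\in H_x,\ t\ge0).
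\]
Together with \eqref{eq:uniform}, this gives the desired property at $x$ for all large $\ell$, with $16$ in place of $4$. Fix such an $\ell$. For $x'$ near $x$ there is a linear isomorphism $H_{x'}\to H_x$ which takes $K_{x'}$ to $K_x$ and distorts all the norms involved by a factor of at most $2$. So the property holds on a neighborhood of $x$. Let $G$ be the interior of the set where it holds. Almost every $x$ lies in $G$ for all large $\ell$, so $\nu(G)\to1$.
\end{proof}

\begin{proposition}\label{prop:far}
For every $\eta\in(0,\frac12)$ there are $\ell,\rho,r>0$ and an exceptional set $\cE$ with the following property. Let $x\notin\cE$, let $w\in\Lambda_x\cap K_x$ be primitive, and assume that $g\ge3$ or that $w$ is ramified. Then for a.e.\ $s$ and all large $N$, the inequality
\[
\#\{0\le k\le N:\ \dist_{a_{k\ell}u_sx}(\xi w,\Lambda)\ge r\}\ge\rho N
\]
holds simultaneously for all $\xi\in\R$ with $\dist(m(w)\xi,\Z)\ge\eta$.
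\end{proposition}

\begin{proof}
Suppose $w$ is ramified. For each $z\in\Lambda$, some coefficient of $\partial(\xi w-z)$ has absolute value at least $\eta$. So on any surface in the orbit, $\dist(\xi w,\Lambda)$ is at least $\eta$ times the length of the shortest saddle connection. Proposition \ref{prop:frequency} gives the conclusion for any $\ell$, with $\rho=\frac12$ and small $r$.

It remains to treat unramified $w$ when $g\ge3$. We may take $\xi\in[\eta,1-\eta]$, and then $\xi w\notin\Lambda$ by primitivity. Since $\cE$ will be $U$-invariant, we may take $s$ to be uniformly distributed in $[0,1)$. With $c$ as in Lemma \ref{lem:segments}, choose $\eps$ so small that
\begin{equation}\label{eq:eps}
(1-\eps)\log\big(e^{-c}+(e^2+1)\eps\big)+\eps\log(e^2+\eps)<-c/2 .
\end{equation}
Take $\ell$ and $G$ from that lemma, with $b=e^{2\ell}$ an integer which is at least $4$. Put
\[
\beta=\frac{\eps}{e^2b},\qquad\rho=\frac{c}{4\log(1/\beta)}.
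\]
Let $G'$ be the open set of surfaces on which every non-zero vector of $\Lambda$ has norm greater than $8br$. Choose $r\le1$ so that $\nu(G')>1-\rho$. Let $\cE$ be given by Proposition \ref{prop:frequency} for $G$ and $G'$.

Put $s_k=\lfloor b^ks\rfloor/b^k$, and let $\cF_k$ be the $\sigma$-algebra generated by $s_k$. Let $x_k=a_{k\ell}u_sx$ and $x'_k=a_{k\ell}u_{s_k}x$. Then $x_k=u_{b^k(s-s_k)}x_k'$, and conditionally on $\cF_k$ the number $b^k(s-s_k)$ is uniform in $[0,1)$. Write $\|\cdot\|_k$ and $\dist_k$ for the norm and distance at $x'_k$. They are within a factor $2$ of those at $x_k$, and they change by a factor of at most $2e^\ell\le b$ when $k$ increases by one.

Set $A_k=e^{-c}+e^2\eps$ if $u_{s'}x'_k\in G$ for some $s'\in[0,1]$, and $A_k=e^2$ otherwise. Then $A_k$ is $\cF_k$-measurable, and the first case holds whenever $x_k\in G$. For every $\cF_k$-measurable segment $\sigma\not\ni0$ parallel to $w$,
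\begin{equation}\label{eq:drift}
\Ex\big(\|\sigma\|_{k+1}^{-1/\ell}\,\big|\,\cF_k\big)\le A_k\|\sigma\|_k^{-1/\ell}.
\end{equation}
Indeed, we always have $\|\sigma\|_{k+1}\ge b^{-1}\|\sigma\|_k$, and $b^{1/\ell}=e^2$. In the first case, Lemma \ref{lem:segments} at $u_{s'}x'_k$ gives $\|\sigma\|_{k+1}\ge e^{c\ell}\|\sigma\|_k$ with conditional probability at least $1-\eps$.

We now construct finite $\cF_k$-measurable lists $\cD_k$ of closed intervals $D\subset[\eta,1-\eta]$ satisfying $|D|\,\|w\|_k\le2r$. Each interval carries an integer penalty $\pen(D)$, and the intervals may overlap. Let $\cD_0$ be any such cover of $[\eta,1-\eta]$, with zero penalties. Call $k$ \emph{thick} if all non-zero $z\in\Lambda$ have $\|z\|_k>4br$. This holds whenever $x_k\in G'$. Each $D\in\cD_k$ contributes the following intervals to $\cD_{k+1}$.
\begin{enumerate}
\item The $b$ equal parts of $D$, each with penalty $\pen(D)+1$.
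\item Suppose that $k$ is thick and that $\|Dw-z\|_k\le br$ for some $z\in\Lambda$. Such a $z$ is unique. Then $D$ also contributes
\[
D^*=\{\xi\in D:\ \|\xi w-z\|_{k+1}\le r\},
\]
with penalty $\pen(D)$, provided this interval is non-empty.
\end{enumerate}
Define
\[
\psi_k(D)=\min\{r,\dist_k(Dw,\Lambda)\}>0,\qquad Z_k=\sum_{D\in\cD_k}\beta^{\pen(D)}\psi_k(D)^{-1/\ell}.
\]
The intervals of type (1) contribute to $Z_{k+1}$ at most $b\beta e^2=\eps$ times the term of $D$ in $Z_k$. In case (2), any lattice point within $\dist_{k+1}$-distance $r$ of $D^*w$ must be $z$. So $\psi_{k+1}(D^*)\ge\|Dw-z\|_{k+1}$, while $\|Dw-z\|_k\ge\psi_k(D)$. By \eqref{eq:drift},
\[
\Ex(Z_{k+1}\mid\cF_k)\le(A_k+\eps)Z_k .
\]
Thus $Z_N/\prod_{k<N}(A_k+\eps)$ is a non-negative supermartingale, and is almost surely bounded. By Proposition \ref{prop:frequency} and \eqref{eq:eps}, almost surely $Z_N\le e^{-cN/2}$ for all large $N$. Since $\psi_N\le1$, every $D\in\cD_N$ then has $\pen(D)\ge2\rho N$.

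Given $\xi$, follow a chain of intervals containing it, choosing type (2) whenever possible. A penalty is incurred at step $k$ only if $k$ is not thick or $\dist_{k+1}(\xi w,\Lambda)>r$. For large $N$, fewer than $\rho N$ indices $k<N$ fail to be thick. Hence $\dist_{x_k}(\xi w,\Lambda)\ge r/2$ for at least $\rho N$ indices $k\le N$. Replacing $r$ by $r/2$ completes the proof.
\end{proof}

\section{Towers}

We recall some facts about Rauzy--Veech induction; see \cite{Ve,Yo}. Let $\cH^*\subset\cH$ be the set of surfaces with no horizontal or vertical saddle connection. Let $x\in\cH^*$, and choose a horizontal separatrix going to the right. An initial segment $I$ of it is \emph{standard} if the vertical leaf through its right endpoint reaches $P$, in one of the two directions, before meeting $I$ again. The return map of the vertical flow to $I$ exchanges $n=\dim H_x$ intervals $I^1,\dots,I^n$, whose left endpoints lie on vertical separatrices.

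The \emph{$j$-th tower} is the half-open orbit segment from a point of $I^j$ to its first return, considered up to sliding the initial point in $I^j$. Its length is its \emph{height}. Closing the towers along $I$ gives a basis $\gamma^1,\dots,\gamma^n$ of $H_1(M^\circ;\Z)$. Passing to the next shorter standard segment is one step of Rauzy--Veech induction, and at most halves the length. The towers over a shorter standard segment are concatenations of the towers over a longer one.

Let $I_t$ be the longest standard segment of length at most $e^{-t}$. We say that its intervals $I_t^j$, its towers and its classes $\gamma_t^j$ have \emph{level} $t$. The objects of level $t+t'$ on $x$ are those of level $t'$ on $a_tx$. If $p,p'$ are two visits of the same tower to $I_t$, let $\gamma(p,p')\in H_1(M^\circ;\Z)$ be the class of the path from $p$ to $p'$ along the tower, closed up along $I_t$.

Given finitely many levels, almost every $x$ has a neighborhood in which, on $\cH^*$, the classes and itineraries of the towers of these levels are constant and their heights are continuous. We also use the following standard estimates \cite{Zo,MMY}, in which $\chi=\chi_2$. They hold for $\nu$-a.e.\ $x$ and $0\ne v\in E_2(x)$, as $t\to\infty$.
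\begin{enumerate}
\item[(T1)] The towers of level $t$ have heights $e^{t+o(t)}$.
\item[(T2)] We have $\max_j|\langle v,\gamma^j_t\rangle|=e^{\chi t+o(t)}$. Moreover, $|\langle v,\gamma(p,p')\rangle|\le e^{\chi t+o(t)}$ for all visits $p,p'$ of a tower of level $t$ to $I_0$.
\item[(T3)] For each $\eps>0$ and large $t$, every tower of level $(1+\eps)t$ visits every interval of level $t$.
\end{enumerate}

\begin{lemma}\label{lem:local}
For all $\eps,r>0$ there are $L_0,c_0>0$ and an open set $G\subset\cH$ with $\nu(G)>1-\eps$ such that the following holds. Let $x\in G\cap\cH^*$, with any choice of separatrix, and let $y\in H_x$ satisfy $\dist_x(y,\Lambda)\ge r$. For all $i,j$, the set $\mathcal V$ of visits of the $j$-th tower of level $L_0$ to $I_0^i$ is non-empty, and for $p_0\in\mathcal V$,
\[
\Big|\frac1{\#\mathcal V}\sum_{p\in\mathcal V}\exp\big(2\pi\sqrt{-1}\,\langle y,\gamma(p_0,p)\rangle\big)\Big|\le e^{-c_0}.
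\]
\end{lemma}

\begin{proof}
Fix $x\in\cH^*$. A suitable short initial piece $I'$ of $I_0^i$ flows onto a standard segment of some horizontal separatrix. So the first return loops to $I'$ generate $H_1(M^\circ;\Z)$. By minimality of the vertical flow, every sufficiently long vertical segment contains a first return to $I'$ of each type. Thus for large $L_0$, the classes $\gamma(p_0,p)$, $p\in\mathcal V$, generate $H_1(M^\circ;\Z)$. The average in the statement then has modulus less than $1$ for every $y\notin\Lambda$. By compactness of $H_x/\Lambda$, this modulus is bounded away from $1$ on $\{\dist_x(y,\Lambda)\ge r/2\}$.

Choose $L_0$ for which this holds on a compact set of measure greater than $1-\eps$, at whose points the towers of levels $0$ and $L_0$ are locally constant. Each of these points has a neighborhood on which the conclusion holds with some $c_0$. Let $G$ be the union of a finite subcover.
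\end{proof}

The next lemma says that the values of $v$ along a tower coincide about as rarely as $e^t$ random points in an interval of length $e^{\chi t}$ would.

\begin{lemma}\label{lem:collisions}
Let $0\le\delta\le1-\chi$. For $\nu$-a.e.\ $x$ and $0\ne v\in E_2(x)$, as $t\to\infty$ through the integers, each tower of level $t$ has at most $e^{(2-\chi-\delta+o(1))t}$ pairs of visits $p,p'$ to $I_0$ with
\[
|\langle v,\gamma(p,p')\rangle|\le e^{-\delta t}.
\]
\end{lemma}

\begin{proof}
Use Veech's coordinates $(\pi,\lambda,\tau)$ for a surface with a standard segment $I$. Here $\pi$ is the permutation, the length vector $\lambda$ records the horizontal periods, and $\tau$ records the vertical periods. The height vector $h$ depends only on $(\pi,\tau)$, and $\nu$ is in the Lebesgue class. By Fubini's theorem we may fix a typical $(\pi,\tau)$, and prove the assertion, for visits to $I$, for a.e.\ $\lambda$ in the simplex
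\[
\Delta=\{\lambda\in\R_{>0}^n:\ \langle h,\lambda\rangle=1\}.
\]
We identify $H_1(M^\circ;\R)$ with $\R^n$ using the towers over $I$, and $H$ with its dual. Then $h$ spans $E_1$, and the horizontal holonomy of $y\in H$ is $\pm\langle y,\lambda\rangle$.

Two nearby surfaces in this family are related by a piecewise affine map whose derivatives have the form $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. This map stays uniformly bi-Lipschitz when $a_{-t}$, $t\ge0$, is applied to both surfaces. Therefore the space
\[
F=\Big\{y\in H:\ \limsup_{t\to\infty}\tfrac1t\log\|y\|_{a_{-t}x}\le-\chi\Big\}
\]
does not depend on $\lambda\in\Delta$. For a.e.\ $\lambda$ it equals $E_1\oplus E_2$. Write $F=\mathrm{span}(h,f)$. Since $E_2$ has zero holonomy, it is spanned by
\[
v_\lambda=f-\langle f,\lambda\rangle h .
\]
To make the normalization of $v$ irrelevant, we count the pairs with $|\langle v_\lambda,\gamma(p,p')\rangle|\le te^{-\delta t}$.

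Fix $\eps>0$. Run the induction until all heights are at least $e^{(1+\eps)t}$ for the first time. This stopping rule depends only on the Rauzy path, so it partitions $\Delta$, up to a null set, into cells. On a cell, the final towers have fixed itineraries and fixed classes $\gamma^j$. The cell is the simplex with vertices $\gamma^j/\langle h,\gamma^j\rangle$. Let $W$ be the length of its image under $\lambda\mapsto\langle f,\lambda\rangle$. For any $\lambda$ in the cell,
\[
W\ge\max_j\left|\frac{\langle f,\gamma^j\rangle}{\langle h,\gamma^j\rangle}-\langle f,\lambda\rangle\right|=\max_j\frac{|\langle v_\lambda,\gamma^j\rangle|}{\langle h,\gamma^j\rangle}.
\]
Call the cell \emph{regular} if its heights are at most $e^{(1+2\eps)t}$ and $W\ge e^{(\chi-1-2\eps)t}$. By (T1) and (T2), a.e.\ $\lambda$ lies in a regular cell for all large $t$.

Let $\lambda$ be uniform in a regular cell. By convexity, the density of $\langle f,\lambda\rangle$ is at most $n/W$. If $p,p'$ are $k\ge1$ visits apart in a final tower and $\gamma=\gamma(p,p')$, then $|\langle h,\gamma\rangle|\ge k\min_ih_i$. Since $\langle v_\lambda,\gamma\rangle=\langle f,\gamma\rangle-\langle f,\lambda\rangle\langle h,\gamma\rangle$, this pair is counted with probability $O(te^{-\delta t}/(kW))$. There are $O(e^{(1+2\eps)t})$ visits. Including the pairs $p=p'$, the expected count is at most
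\[
O(e^{(1+2\eps)t})\big(1+t^2e^{(1-\chi-\delta+2\eps)t}\big)=O\big(t^2e^{(2-\chi-\delta+4\eps)t}\big),
\]
uniformly over regular cells. By Markov's inequality and the Borel--Cantelli lemma, for a.e.\ $\lambda$ the count is eventually at most $e^{(2-\chi-\delta+5\eps)t}$. By (T1), for large $t$ every tower of level $t$ occurs inside one of the final towers. As $\eps$ is arbitrary, the lemma follows.
\end{proof}

Fix once and for all an integer $J\ge2$ with $J\chi\le J-1$. This is possible because $\chi<1$.

\begin{definition}\label{def:good}
Let $x\in\cH^*$ and $0\ne v\in K_x$. The pair $(x,[v])$ is \emph{$(L,\eps)$-good} if the following hold for every choice of separatrix, with $A=\max_j|\langle v,\gamma_0^j\rangle|$.
\begin{enumerate}
\item[(a)] The heights of level $0$ are at most $e^{\eps L}$, and those of level $JL$ are at least $e^{(J-\eps)L}$.
\item[(b)] For $1\le k<J$, each tower of level $(k+1)L$ visits each interval of level $kL$ at least $e^{(1-\eps)L}$ times.
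\item[(c)] For all visits $p,p'$ of a tower of level $JL$ to $I_0$, we have $|\langle v,\gamma(p,p')\rangle|\le Ae^{(J\chi+\eps)L}$.
\item[(d)] Each tower of level $JL$ has at most $e^{(2(J-1)-J\chi+\eps)L}$ ordered pairs of visits $p,p'$ to $I_L$ with $|\langle v,\gamma(p,p')\rangle|\le A$.
\end{enumerate}
\end{definition}

\begin{corollary}\label{cor:good}
For every $\eps\in(0,\chi)$ and all large integers $L$, there is an open set $G\subset\widehat\cH$ with $\widehat\nu(G)>1-\eps$, all of whose points over $\cH^*$ are $(L,\eps)$-good.
\end{corollary}

\begin{proof}
By (T1)--(T3), conditions (a)--(c) hold with strict inequalities with $\widehat\nu$-probability tending to one as $L\to\infty$. For (b), split a tower of level $(k+1)L$ into towers of level $(k+\eps/2)L$, each of which visits every interval of level $kL$.

For (d), normalize $v$ by $\max_j|\langle v,\gamma^j_L\rangle|=1$. By (T2), $A\le e^{-(\chi-\eps/2)L}$ with probability tending to one. The surface $a_Lx$ has law $\nu$, and $v$ is normalized at its level $0$. Apply Lemma \ref{lem:collisions} to it, as a statement about convergence in probability, with
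\[
t=(J-1)L,\qquad\delta=\frac{\chi-\eps/2}{J-1}\le1-\chi .
\]
Since $(2-\chi-\delta)t=(2(J-1)-J\chi+\eps/2)L$, condition (d) also holds with probability tending to one.

Where the towers are locally constant, the strict inequalities in (a)--(c) persist under small perturbations of $(x,[v])$. So does each inequality $|\langle v,\gamma(p,p')\rangle|>A$, and hence so does (d).
\end{proof}

\section{Ergodicity of recurrent $\Z$-covers}

Let $x\in\cH^*$, choose a separatrix, and let $w\in\Lambda_x\cap K_x$ be primitive. Let $T$ be the return map to $I_0$, and let $\varphi:I_0\to\Z$ equal $\langle w,\gamma_0^j\rangle$ on $I_0^j$. As in \cite{HoW}, the vertical flow on $\widetilde M_w$ has a cross-section with return map
\[
T_\varphi(z,q)=(Tz,q+\varphi(z)),\qquad(z,q)\in I_0\times\Z .
\]
For a half-open vertical segment $\sigma$, put $\varphi(\sigma)=\sum_{z\in\sigma\cap I_0}\varphi(z)$. This is additive in $\sigma$. It equals $\langle w,\gamma(p,p')\rangle$ if $\sigma$ runs from a visit $p$ to a later visit $p'$.

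Suppose that $0\le t<t'$ and that the $j$-th tower of level $t'$ visits $I_t^i$. Choose one of these visits uniformly, and let $\mu^{ij}_{t,t'}$ be the law of $\varphi(\sigma)$, where $\sigma$ is the part of the tower preceding the visit. Sorting visits by the intermediate tower in which they lie, we find that for $t<t'<t''$,
\begin{equation}\label{eq:mixture}
\mu^{ik}_{t,t''}\ \text{ is a convex combination of the measures }\ \mu^{ij}_{t,t'}*\mu^{jk}_{t',t''}.
\end{equation}

Fix $L>0$. A \emph{path from $k_0$ to $N$} is a sequence $\bj=(j_{k_0},\dots,j_N)$ for which all the measures
\[
\mu_k=\mu^{j_kj_{k+1}}_{kL,(k+1)L},\qquad k_0\le k<N,
\]
are defined. We put $\mu_\bj=\mu_{k_0}*\dots*\mu_{N-1}$. Fourier transforms are given by $\widehat\mu(\xi)=\sum_q\mu(q)\exp(2\pi\sqrt{-1}\,q\xi)$.

\begin{lemma}\label{lem:criterion}
Let $m\ge1$. Suppose that for every $k_0$ there is $N>k_0$ such that $\|\mu_\bj-\delta_m*\mu_\bj\|_1\le1$ for all paths $\bj$ from $k_0$ to $N$. Then every $T_\varphi$-invariant set is invariant, up to a null set, under $(z,q)\mapsto(z,q+m)$.
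\end{lemma}

\begin{proof}
Let $F$ be the indicator function of an invariant set for which this fails. For some $q$, the function $\Phi(z)=F(z,q)-F(z,q+m)$ takes one of the values $\pm1$ on a set of positive measure. The images of the intervals of level $k_0L$ under the iterates of $T$ preceding their return form a partition of $I_0$ into intervals. Its mesh tends to zero as $k_0\to\infty$. By the Lebesgue density theorem, for some $k_0$ there is an element $B$ of this partition on which the average of $\Phi$ has modulus greater than $\frac12$.

Take $N$ from the hypothesis, and let $z$ be uniform in $B$. Let $z_k$ be the last visit of its orbit to $I_{kL}$ at a time $\le0$, and let $j_k$ be the index of the interval containing $z_k$. The points with a given path $\bj$ form a disjoint union of translates of $I_{NL}^{j_N}$, one for each choice of a visit at each of the $N-k_0$ stages. So conditionally on $\bj$ and $z_N$, the variable $S=\varphi([z_N,z))$ has as its law a translate of $\mu_\bj$. By invariance,
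\[
\Phi(z)=F(z_N,q-S)-F(z_N,q+m-S).
\]
As $0\le F\le1$, the conditional expectation of $\Phi$ has modulus at most $\frac12\|\mu_\bj-\delta_m*\mu_\bj\|_1\le\frac12$. This contradicts the choice of $B$.
\end{proof}

In the next two propositions, $x_0$ has no horizontal saddle connection and $w\in\Lambda_{x_0}\cap K_{x_0}$ is primitive. The measures are those of $x=u_sx_0$, which lies in $\cH^*$ for all but countably many $s$.

\begin{proposition}[Fourier decay]\label{prop:decay}
For every $\eta\in(0,\frac12)$ there are $c_1,L_1>0$ and an exceptional set $\cE$ with the following property. Let $x_0\notin\cE$, and assume that $g\ge3$ or that $w$ is ramified. Then for a.e.\ $s$, all $L\ge L_1$, all $k_0$ and all large $N$, every path $\bj$ from $k_0$ to $N$ satisfies
\[
|\widehat\mu_\bj(\xi)|\le e^{-c_1NL}\qquad\text{whenever }\dist(m(w)\xi,\Z)\ge\eta .
\]
\end{proposition}

\begin{proof}
Take $\ell,\rho,r$ from Proposition \ref{prop:far}. Take $L_0,c_0,G$ from Lemma \ref{lem:local}, with $\eps=\rho/2$. Let $\cE$ be the union of the exceptional sets of Proposition \ref{prop:far} and of Proposition \ref{prop:frequency} for $G$. For large $N$ and each $\xi$ as above, there are at least $\rho NL/(3\ell)$ times $t\in\ell\Z\cap[0,NL]$ with
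\[
a_tx\in G\qquad\text{and}\qquad\dist_{a_tx}(\xi w,\Lambda)\ge r.
\]
At each such time, $|\widehat\mu^{ij}_{t,t+L_0}(\xi)|\le e^{-c_0}$ for all $i,j$.

We can select at least $2c'NL$ of these times so that the intervals $[t,t+L_0]$ are disjoint, where $c'>0$ depends only on $\rho$, $\ell$ and $L_0$. Discard the intervals which contain one of $0,L,\dots,NL$, and those which lie below $k_0L$. This discards at most $N+O(1)$ intervals. If $L\ge L_1=2/c'$ and $N$ is large, at least $c'NL$ remain. By \eqref{eq:mixture}, $\mu_\bj$ is a convex combination of convolutions having a factor $\mu^{ij}_{t,t+L_0}$ for each remaining interval. So we may take $c_1=c_0c'$.
\end{proof}

Note that $c_1$ does not depend on $L$. In the next estimate, by contrast, the loss $\eps$ can be made arbitrarily small by increasing $L$.

\begin{proposition}[An $L^p$ bound with $p<2$]\label{prop:Lp}
For every $\eps\in(0,\chi)$ and all large integers $L$, there is an exceptional set $\cE$ with the following property. Let $x_0\notin\cE$. For a.e.\ $s$ and all $k_0$, there are infinitely many $N$, and numbers $D_N\to\infty$, such that for every path $\bj$ from $k_0$ to $N$,
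\[
\operatorname{supp}\mu_\bj\subset[-D_N,D_N]\qquad\text{and}\qquad\int_0^1|\widehat\mu_\bj(\xi)|^{2-2/J}\,d\xi\le\frac{e^{6J\eps NL}}{D_N}.
\]
\end{proposition}

\begin{proof}
Let $L$ be so large that Corollary \ref{cor:good} applies and $e^{\eps L}\ge42$. Let $\cE$ be given by Proposition \ref{prop:frequency} for the resulting open set, with step $L$. Call $k$ \emph{good} if $a_{kL}(x,[w])$ is $(L,\eps)$-good. For a.e.\ $s$ and large $N$, at most $\eps N$ indices $k\le N$ are not good.

Define
\[
R(t)=\max\{|\varphi(\sigma)|:\ \sigma\text{ a half-open vertical segment of length at most }e^t\}.
\]
Then $R\ge1$, and additivity gives
\begin{equation}\label{eq:R}
R(t)\le R(t+t')\le2e^{t'}R(t)\qquad(t'\ge0).
\end{equation}
Let $N$ be large and good, and put $D_N=e^{\eps NL}R(NL)$. By condition (a) of Definition \ref{def:good}, the points in the support of $\mu_\bj$ have absolute value at most $R(NL+\eps L)\le D_N$.

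For $i\in\Z/J\Z$, let $\Pi_i=\prod_{k\not\equiv i}|\widehat\mu_k|^2$. Each index is omitted from exactly one of these products, so $|\widehat\mu_\bj|^{2-2/J}=\prod_i\Pi_i^{1/J}$. By H\"older's inequality, it suffices to show that for each $i$,
\begin{equation}\label{eq:goal}
\int_0^1\Pi_i\,d\xi\le\frac{e^{5J\eps NL}}{R(NL)}.
\end{equation}

Let all the variables $X_k,X_k'$ be independent, with $X_k$ and $X'_k$ of law $\mu_k$. Put
\[
Y_k=\sum_{q=k+1}^{k+J-1}(X_q-X_q').
\]
Let $\mathcal K$ be the set of $k\equiv i$ with $k_0\le k\le N-J$. The variables $Y_k$, $k\in\mathcal K$, are independent. Dropping the factors of $\Pi_i$ which they do not involve gives
\[
\int_0^1\Pi_i\,d\xi\le\Prob\Big(\sum_{k\in\mathcal K}Y_k=0\Big).
\]

For a good $k\in\mathcal K$, put $B_k=R(kL+\eps L)$. By (a), $B_k$ bounds $|\varphi|$ on every part of a tower of level $kL$. Every value of $\sum_{k'\in\mathcal K,\,k'<k}Y_{k'}$ is a difference of two points in the support of $\mu_{k_0}*\dots*\mu_{k-1}$. Up to sign, it is therefore the value of $\varphi$ on a part of such a tower. So if the whole sum vanishes, then
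\[
\Big|\sum_{k'\in\mathcal K,\ k'\ge k}Y_{k'}\Big|\le B_k\qquad\text{for every good }k\in\mathcal K.
\]
Revealing the $Y_k$ in decreasing order of $k$, we obtain
\begin{equation}\label{eq:product}
\int_0^1\Pi_i\,d\xi\le\prod_{k\in\mathcal K\text{ good}}Q_k,\qquad Q_k=\sup_{y\in\R}\Prob(|Y_k-y|\le B_k).
\end{equation}

We next compare $Q_k$ with the growth of $R$. Fix a good $k$, and write $t=kL$, $B=B_k$ and $A=\max_j|\langle w,\gamma_t^j\rangle|$. Then $1\le A\le B$. We have $Y_k=S-S'$, where $S=X_{k+1}+\dots+X_{k+J-1}$ and $S'$ is an independent copy. The variable $S$ is determined by a visit of one tower of level $t+JL$ to $I_{t+L}$. By (b), this visit is uniform in a set of at least $e^{(J-1)(1-\eps)L}$ visits. So (d) gives
\[
\Prob(|Y_k|\le A)\le e^{(-J\chi+(2J-1)\eps)L}.
\]
For $a\in\Z$, let $\omega_a=\Prob(aA\le S<(a+1)A)$. Then $\sum_a\omega_a^2\le\Prob(|Y_k|\le A)$. The event $|S-S'-y|\le B$ allows at most $2B/A+3\le5B/A$ values for the difference between the indices of the intervals containing $S$ and $S'$. By the Cauchy--Schwarz inequality, each value has probability at most $\sum_a\omega_a^2$. Hence
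\begin{equation}\label{eq:Q}
Q_k\le\min\Big\{1,\ \frac{5B}{A}\,e^{(-J\chi+(2J-1)\eps)L}\Big\}.
\end{equation}

By (a), a vertical segment of length at most $e^{t+JL}$ is cut by $I_{t+JL}$ into at most $3e^{\eps L}$ pieces. Each piece lies in a tower of level $t+JL$. It consists of a stretch between two visits to $I_t$, possibly empty, and at most two parts of towers of level $t$. So (c) gives
\[
R(t+JL)\le3e^{\eps L}\big(Ae^{(J\chi+\eps)L}+2B\big).
\]
Multiplying by \eqref{eq:Q} and using $B\le2e^{\eps L}R(t)$, we get
\[
Q_k\,R(t+JL)\le21e^{(2J+1)\eps L}B\le e^{(2J+3)\eps L}R(t)\le e^{4J\eps L}R(t).
\]
If $k$ is not good, we still have $R(kL+JL)\le e^{2JL}R(kL)$ by \eqref{eq:R}.

Multiply these inequalities over $k\in\mathcal K$. There are at most $N/J$ good indices and at most $\eps N$ others, and the values of $R$ telescope. We obtain
\[
\prod_{k\in\mathcal K\text{ good}}Q_k\le e^{(4+2J)\eps NL}\,\frac{R((k_0+J)L)}{R((N-J)L)}\le\frac{Ce^{4J\eps NL}}{R(NL)},
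\]
where $C$ does not depend on $N$ or $\bj$. With \eqref{eq:product}, this proves \eqref{eq:goal} for large $N$.
\end{proof}

\begin{theorem}[Ergodicity]\label{thm:main}
Let $\cH$ be a connected component of a stratum of translation surfaces of genus $g\ge2$, possibly with marked points. There is a finite union $\cE$ of proper affine invariant submanifolds of $\cH$ with the following property. Let $(M,P)\in\cH\smallsetminus\cE$, and let $\widetilde M_w$ be any recurrent $\Z$-cover of $M\smallsetminus P$. If $g=2$, assume that it is ramified. Then the straight-line flow on $\widetilde M_w$ is ergodic with respect to Lebesgue measure in almost every direction.
\end{theorem}

\begin{proof}
Fix a smooth even function $\theta:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $\eta<\frac14$, the summable sequence $\kappa_0(q)=\eta\,\widehat\theta(\eta q)$ has Fourier transform $\theta(\xi/\eta)$ on $[-\frac12,\frac12]$. Moreover,
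\[
\|\kappa_0-\delta_1*\kappa_0\|_1\le\eta\,\|(\widehat\theta\,)'\|_{L^1(\R)}.
\]
Fix $\eta$ for which the right side is at most $\frac12$. Take $c_1$ and $L_1$ from Proposition \ref{prop:decay}. Choose $\eps<\min\{\chi,c_1/(3J^2)\}$, and then an integer $L\ge L_1$ to which Proposition \ref{prop:Lp} applies. Let $\cE$ be the union of the exceptional sets of these two propositions. All these choices depend only on $\cH$.

Let $x_0=(M,P)\notin\cE$. After a rotation, we may assume that $x_0$ has no horizontal saddle connection. Put $m=m(w)$, and let $\kappa$ be the image of $\kappa_0$ under multiplication by $m$. Then $0\le\widehat\kappa\le1$, we have $\widehat\kappa(\xi)=1$ when $\dist(m\xi,\Z)\le\eta$, and $\|\kappa-\delta_m*\kappa\|_1\le\frac12$.

Fix a typical $s$ and any $k_0$. Let $N$ be large and as in Proposition \ref{prop:Lp}. For a path $\bj$ from $k_0$ to $N$, put $f=\mu_\bj-\kappa*\mu_\bj$. By Parseval's identity and the two propositions,
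\[
\|f\|_2^2\le\int_{\dist(m\xi,\Z)\ge\eta}|\widehat\mu_\bj|^{2/J}\,|\widehat\mu_\bj|^{2-2/J}\,d\xi\le\frac{e^{(6J\eps-2c_1/J)NL}}{D_N},
\]
where the integral is over a subset of $[0,1]$. The exponent is negative. Splitting the sum defining $\|f\|_1$ at $|q|=2D_N$ gives
\[
\|f\|_1\le(4D_N+1)^{1/2}\|f\|_2+\sum_{|q|>D_N}|\kappa(q)|,
\]
which tends to zero uniformly in $\bj$. Hence for a suitable $N$ and all $\bj$,
\[
\|\mu_\bj-\delta_m*\mu_\bj\|_1\le2\|f\|_1+\|\kappa-\delta_m*\kappa\|_1\le1 .
\]

By Lemma \ref{lem:criterion}, in almost every direction each flow-invariant subset of $\widetilde M_w$ is invariant under the subgroup $m\Z$ of the deck group. It is then the preimage of an invariant subset of $\widetilde M_w/m\Z$. With its punctures filled in, this quotient is a connected compact translation surface. By \cite{KMS} it is ergodic in almost every direction, and the theorem follows.
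\end{proof}

\section{Examples}

\subsection{Square-tiled surfaces}

Suppose that $M$ is square-tiled and that $P$ consists of vertices of the tiling. Then $\Lambda_x\cap K_x$ has rank $2g-3+\#P$, so $M$ has infinitely many recurrent $\Z$-covers. We rescale $M$ to have area one.

\begin{corollary}\label{cor:square}
Let $g\ge3$. Among the surfaces in $\cH$ tiled by at most $N$ squares, the proportion for which every recurrent $\Z$-cover is ergodic in almost every direction tends to $1$ as $N\to\infty$.
\end{corollary}

\begin{proof}
These surfaces are the integer points in period coordinates, and their number is asymptotically given by the Masur--Veech volume (see \cite{EO}). So they equidistribute with respect to $\nu$. The set $\cE$ is closed and $\nu$-null.
\end{proof}

By \cite[Theorems 1.1 and 1.3]{EFW}, the affine group of a square-tiled surface outside a suitable exceptional set acts on $K^0_x$ with Zariski dense image in the symplectic group. The stabilizer of an unramified $w$ then has infinite index, so by \cite{HoW} the Veech group of $\widetilde M_w$ is not a lattice. Thus these covers are not among those treated in \cite{HuW}.

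\begin{corollary}\label{cor:hyp}
For every surface in $\cH^{hyp}(4)$ outside finitely many closed $\SL(2,\R)$-orbits, every unramified recurrent $\Z$-cover is ergodic in almost every direction.
\end{corollary}

\begin{proof}
By \cite{NW}, every orbit in $\cH^{hyp}(4)$ is closed or dense. So $\cE$ is a finite union of closed orbits.
\end{proof}

\subsection{Staircases over surfaces of genus two}

The \emph{degree} of a square-tiled surface $M$ is the degree of the map $M\to\R^2/\hol(H_1(M;\Z))$.

\begin{corollary}\label{cor:11}
There is $d_0$ with the following property. Let $M\in\cH(1,1)$ be square-tiled of degree at least $d_0$, and let $P$ consist of its two singularities. A recurrent $\Z$-cover of $M^\circ$ is ergodic in almost every direction if it is ramified, and is non-ergodic in almost every direction if it is unramified.
\end{corollary}

\begin{proof}
By McMullen's classification \cite{Mc}, each proper orbit closure in $\cH(1,1)$ lies in the locus of eigenforms of a single discriminant. A square-tiled surface of degree $d$ has discriminant $d^2$. So the square-tiled surfaces in $\cE$ have bounded degree, and the first assertion follows from Theorem \ref{thm:main}. The second is \cite[Theorem 1.4]{FU}.
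\end{proof}

\subsection{Arbitrary ramification}

The set $\cE$ may depend on the number of marked points. For surfaces with dense orbit this dependence plays no role.

\begin{corollary}
Suppose that $M$ has dense $\SL(2,\R)$-orbit in a non-hyperelliptic component of a stratum of genus at least three, without marked points. Then every recurrent $\Z$-cover of $M$, ramified over any finite set, is ergodic in almost every direction.
\end{corollary}

\begin{proof}
Apisa \cite{Ap} proved that for such an $M$ and every finite $P$, the pair $(M,P)$ has dense orbit in its component of the marked stratum. So it lies in no exceptional set.
\end{proof}

\subsection{The hypotheses are needed}\label{sec:sharp}

Square-tiled surfaces are dense in each stratum. By \cite[Theorem 1.4]{FU}, Theorem \ref{thm:main} therefore fails for unramified covers in genus two, whichever exceptional set is removed.

The set $\cE$ cannot be omitted in any genus $g\ge3$. Let $\widetilde M$ be an unramified recurrent $\Z$-cover of a square-tiled surface of genus two. The quotient $\widetilde M/(g-1)\Z$ is a compact surface of genus $g$, and $\widetilde M$ is a recurrent $\Z$-cover of it which is non-ergodic in almost every direction. We do not know how to describe the smallest possible $\cE$, or whether any exceptional set is needed for ramified covers.

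\end{document}
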